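\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\rm (\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{{\mathfrak m}}
\allowdisplaybreaks

\begin{document}

\title{Ground states and Bose--Einstein condensation for the complex
$\Phi^4_3$-quantum field model at finite density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinite-volume ground states of the complex $\Phi^4_3$-model
for every coupling constant, mass parameter and chemical potential, as
subsequential limits of lattice approximations. We prove that, whenever the
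$U(1)$-symmetry is broken in the vacuum, these states have off-diagonal
long-range order at every chemical potential, and so at arbitrarily large
charge density. For nonzero chemical potential the Euclidean action is
complex and is not reflection positive in space. Our main tool is a
correlation inequality stating that a chemical potential never decreases the
symmetrized two-point function of a ferromagnetic two-component field.
\end{abstract}

{\bf AMS Classification Numbers:} 81T08, 81T25, 82B10, 82B20, 82B26, 60K35

\section{Introduction}\label{sec:intro}

This paper gives a construction of the charged $\Phi^4_3$-model in states
with a nonzero density of matter, and a proof of Bose--Einstein condensation
in such states. To explain why the existing constructions do not reach these
states, we first recall how the problem arises and what is known about the
vacuum.

A charged scalar field $\Phi=\phi_1+i\phi_2$ in two space dimensions, with
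conjugate momenta $\pi=(\pi_1,\pi_2)$, has the heuristic Hamiltonian and the
conserved charge
\[
H=\int\Big(\frac12|\pi|^2+\frac12|\nabla\phi|^2+\frac r2|\phi|^2
+\frac\lambda4|\phi|^4\Big)dx,\qquad Q=\int(\phi_1\pi_2-\phi_2\pi_1)\,dx ,
\]
where $\phi=(\phi_1,\phi_2)$, $\lambda>0$ and $r\in\R$. The vacuum is the
ground state of $H$. Matter at zero temperature is described by the ground
states of $K=H-\mu Q$, where $\mu$ is the chemical potential. For the free
field $K$ is unbounded below as soon as $\mu^2>r$. Thus the existence of a
ground state for large $\mu$ is itself an effect of the interaction.

The vacuum of the $\Phi^4_3$-model has been studied for fifty years. Its
stability was proved by Glimm and Jaffe \cite{GJ}, and the infinite-volume
theory was obtained at weak coupling in \cite{FO} and \cite{MS}. Brydges,
Fr\"ohlich and Sokal \cite{BFSo1,BFSo2} gave a construction based on
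correlation inequalities. Fr\"ohlich, Simon and Spencer \cite{FSS} showed by
reflection positivity that the symmetry is broken when $r$ is sufficiently
negative. Following Hairer's work \cite{Ha} and the global bounds of
\cite{MW}, Albeverio and Kusuoka \cite{AK} constructed the Euclidean measure
on the torus from the stochastic quantization equation, as a limit of
invariant measures of finite-dimensional approximations. For the subsequent
development of stochastic quantization on $\R^3$ see \cite{GH}, \cite{DHYZ}
and \cite{Erg}.

These Euclidean constructions all start from a probability measure. The
Euclidean action associated to $K$ is, however,
\begin{equation}\label{eq:action}
\int\Big(\frac12|\partial_t\phi|^2+\frac12|\nabla\phi|^2
+\frac{r-\mu^2}2|\phi|^2+\frac\lambda4|\phi|^4
-i\mu(\phi_1\partial_t\phi_2-\phi_2\partial_t\phi_1)\Big)dt\,dx .
\end{equation}
The last term is imaginary, and it also destroys reflection positivity in the
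space directions, on which the argument of \cite{FSS} rests. In physics the
model (\ref{eq:action}) is called the relativistic Bose gas. Its condensation
was discussed in \cite{Ka} and \cite{HW}, and it is a standard test case for
numerical approaches to the ``sign problem'', among them complex stochastic
quantization (see \cite{Aa} and \cite{GK}). Condensed equilibrium states have
been constructed as formal power series in \cite{BFP}. We know of no
nonperturbative construction of the continuum model at nonzero density in
three space-time dimensions.

\begin{rem}
For nonrelativistic lattice bosons, reflection positivity gives condensation
at half filling (see \cite{KLS}), which corresponds to $\mu=0$ here. Proofs
of condensation for the dilute three-dimensional hard-sphere gas have recently
appeared in the preprints \cite{OA1} and \cite{OA2}. The present setting is
different: pairs are created, an ultraviolet renormalization is needed, and
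neither the density nor the coupling is small. We do not use those works.
\end{rem}

Our main result is Theorem \ref{thm:main}. For all $\lambda>0$ and
$r,\mu\in\R$ we remove the lattice cut-off and the volume cut-off along
subsequences, with the counterterms of the vacuum theory. The limits are
translation invariant and reflection positive in time. Their charge density
is finite and tends to infinity with $\mu$. The symmetrized two-point function
dominates that of the vacuum. Consequently there is off-diagonal long-range
order for every $\mu$ whenever there is long-range order for $\mu=0$, which is
the case for all $r$ below a threshold $r_c(\lambda)>-\infty$. In this region
the density is nonzero for every $\mu\ne0$. When the vacuum is symmetric we
construct the states for all $\mu$, but we do not prove the condensation which
is expected there at large $\mu$.

The proof has two new ingredients. The first is Theorem \ref{thm:para}, a
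paramagnetic inequality. A chemical potential is an imaginary vector potential.
Messager, Miracle-Sol\'e and Pfister \cite{MMP} used Ginibre's duplication of
variables \cite{Gi} to show that a real vector potential decreases the
correlations of plane rotators. We combine this duplication with the
Cauchy--Schwarz argument by which Regev and Stephens-Davidowitz \cite{RS}
proved their inequality for Gaussian sums over lattices (see \cite{AHPS} for
its use in statistical mechanics), and find that an imaginary vector potential
has the opposite effect. The second ingredient is an ultraviolet-uniform bound
of the charge by the energy, Lemma \ref{lem:energy}. It reduces the a priori
estimates at finite density to estimates of the vacuum at other values of $r$.
We need the latter for a lattice with continuous time, uniformly in the
volume, and so we prove them. They are versions of results in \cite{BFSo2},
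\cite{GJ} and \cite{FSS}.

The paper is arranged as follows. Section \ref{sec:ineq} contains the
correlation inequalities, on arbitrary finite graphs. In Section
\ref{sec:vacuum} we define the lattice approximation and estimate its vacuum.
In Section \ref{sec:main} we turn on the chemical potential, pass to the limit
and prove the main theorem. The Appendix recalls how the inequalities needed
for $\mu=0$ follow from the random walk representation.

\section{Planar spins and correlation inequalities}\label{sec:ineq}

Let $(V,E)$ be a finite graph with a fixed orientation $e=(u,v)$ of each edge,
and write $\nabla_e\theta:=\theta_u-\theta_v$ for $\theta\in(\R/2\pi\Z)^V$.
For $J\in[0,\infty)^E$, $A\in\R^E$ and $q\in\Z^V$ let
\[
z_J(A,q):=\int e^{iq\cdot\theta}
\exp\Big(\sum_eJ_e\cos(\nabla_e\theta-iA_e)\Big)d\theta,\qquad
g_J(A,q):=\frac{z_J(A,q)}{z_J(A,0)},
\]
where $d\theta$ is the normalized Haar measure. Since
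$2\cos(x-iA)=e^Ae^{ix}+e^{-A}e^{-ix}$, expanding the exponential shows that
$z_J(A,q)\ge0$ and $z_J(A,0)\ge1$.

\begin{prop}\label{prop:par}
For $X,Y\in\R^E\times\Z^V$,
\[
z_J(X)^2\,z_J(Y)^2\le z_J(X+Y)\,z_J(X-Y)\,z_J(0)^2 .
\]
In particular, for all $A$ and $q$,
\begin{equation}\label{eq:rotor}
g_J(A,q)\,g_J(A,-q)\ge g_J(0,q)^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $X=(A,q)$ and $Y=(A',q')$. The map
$(\alpha,\beta)\mapsto(\theta,\theta')=(\alpha+\beta,\alpha-\beta)$ is a
surjective homomorphism of tori, so it preserves the Haar measure. Under this
map $q\cdot\theta+q'\cdot\theta'=(q+q')\cdot\alpha+(q-q')\cdot\beta$ and
\begin{align*}
&\cos(\nabla_e\theta-iA_e)+\cos(\nabla_e\theta'-iA'_e)\\
&\qquad=2\cos\Big(\nabla_e\alpha-i\frac{A_e+A'_e}2\Big)
\cos\Big(\nabla_e\beta-i\frac{A_e-A'_e}2\Big).
\end{align*}
For $k\in\{0,1,2,\dots\}^E$ define the nonnegative numbers
\[
v_k(A,q):=\prod_e\Big(\frac{(2J_e)^{k_e}}{k_e!}\Big)^{1/2}
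\int e^{iq\cdot\alpha}\prod_e\cos^{k_e}\Big(\nabla_e\alpha-\frac{iA_e}2\Big)d\alpha .
\]
Expanding the exponential we obtain
$z_J(X)z_J(Y)=\sum_kv_k(X+Y)v_k(X-Y)$. The case $Y=0$ of this identity reads
$\sum_kv_k(X)^2=z_J(X)z_J(0)$. Hence the first assertion is the
Cauchy--Schwarz inequality. For (\ref{eq:rotor}) take $X=(A,0)$ and $Y=(0,q)$.
\end{proof}

Next we let the lengths of the spins fluctuate. For
$\Phi_v=\phi_1(v)+i\phi_2(v)\in{\mathbb C}$ let $\la\cdot\ra_A$ be the
normalized integral with respect to the complex weight
\begin{equation}\label{eq:weight}
\exp\Big(\sum_{e=(u,v)}\frac{J_e}2\big(e^{A_e}\Phi_u\bar\Phi_v
+e^{-A_e}\bar\Phi_u\Phi_v\big)
-w\sum_v\Big(\frac{a_v}2|\Phi_v|^2+\frac\lambda4|\Phi_v|^4\Big)\Big)\prod_vd\Phi_v ,
\end{equation}
where $a_v\in\R$, $\lambda>0$, and $w>0$ is a volume element. Every monomial
in the $\Phi_v$ and $\bar\Phi_v$ has nonnegative expectation.

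\begin{thm}\label{thm:para}
For all $A\in\R^E$ and $x,y\in V$,
\[
\la\Phi_x\bar\Phi_y\ra_A\,\la\bar\Phi_x\Phi_y\ra_A\ge\la\Phi_x\bar\Phi_y\ra_0^2 .
\]
In particular, $\la\phi(x)\cdot\phi(y)\ra_A\ge\la\phi(x)\cdot\phi(y)\ra_0$.
\end{thm}

\begin{proof}
Write $\Phi_v=\rho_ve^{i\theta_v}$ and $J(\rho)_e:=J_e\rho_u\rho_v$.
Integrating (\ref{eq:weight}) over $\theta$ gives a probability measure $P_A$
for $\rho$, whose density with respect to a fixed product measure is
proportional to $z_{J(\rho)}(A,0)$. Denote its expectation by $E_A$. Let
$q=\delta_x-\delta_y$ and $F(\rho):=\rho_x\rho_y\,g_{J(\rho)}(0,q)$. By the
Cauchy--Schwarz inequality and (\ref{eq:rotor}),
\[
\la\Phi_x\bar\Phi_y\ra_A\la\bar\Phi_x\Phi_y\ra_A
=E_A[\rho_x\rho_yg_{J(\rho)}(A,q)]\,E_A[\rho_x\rho_yg_{J(\rho)}(A,-q)]\ge E_A[F]^2 .
\]
Since $E_0[F]=\la\Phi_x\bar\Phi_y\ra_0$, it remains to show that
$E_A[F]\ge E_0[F]$.

For $e=(u,v)$ put $q_e=\delta_u-\delta_v$. Applying (\ref{eq:rotor}) again, we
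have
\[
\frac{\partial\log z_J(A,0)}{\partial J_e}
=\frac{e^{A_e}g_J(A,q_e)+e^{-A_e}g_J(A,-q_e)}2
\ge g_J(0,q_e)=\frac{\partial\log z_J(0,0)}{\partial J_e}.
\]
Hence $dP_A/dP_0$ is a nondecreasing function of $\rho$. Ginibre's inequality
\cite{Gi} states that for $A=0$ any two of the functions $\cos(q\cdot\theta)$
have nonnegative covariance. It implies that $F$ is nondecreasing and that
$\partial_{\rho_u}\partial_{\rho_v}\log z_{J(\rho)}(0,0)\ge0$ for $u\ne v$.
So $P_0$ satisfies the FKG inequality \cite{FKG}, and
$E_A[F]=E_0[F\,dP_A/dP_0]\ge E_0[F]$.
\end{proof}

Higher moments will be controlled by the Lee--Yang property, which survives in
the presence of $A$. Write $\xi\cdot\Phi=\sum_v\xi_v\Phi_v$.

\begin{prop}\label{prop:LY}
For $\xi,\zeta\in[0,\infty)^V$ there are $\gamma_j\ge0$ such that
$\la e^{s(\xi\cdot\Phi+\zeta\cdot\bar\Phi)}\ra_A=\prod_j(1+\gamma_js^2)$ for
$s\in{\mathbb C}$. Moreover,
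\begin{equation}\label{eq:gauss}
\la(\xi\cdot\Phi)^k(\zeta\cdot\bar\Phi)^k\ra_A
\le k!\,\la(\xi\cdot\Phi)(\zeta\cdot\bar\Phi)\ra_A^k,\qquad k\in{\mathbb N}.
\end{equation}
\end{prop}

\begin{proof}
We follow Lieb and Sokal \cite{LS}. Call a polynomial stable if it is
identically zero or has no zeros when all variables have positive real part.
Let ${\mathcal P}$ be the set of locally uniform limits of stable polynomials.
If $P_1$ and $P_2$ are stable, then so is $P_1(\partial)P_2$ (Proposition 2.2
in \cite{LS}).

The Laplace transform of $\phi_1$ under a single-spin measure in
(\ref{eq:weight}) has only imaginary zeros (see \cite{DN}), and has order
$4/3$. By rotation invariance and Hadamard's theorem, the integral of
$e^{\xi_v\Phi_v+\zeta_v\bar\Phi_v}$ under that measure is a constant times
$\prod_j(1+c_j\xi_v\zeta_v)$ with $c_j>0$. This function belongs to
${\mathcal P}$. A factor $e^{c\Phi_u\bar\Phi_v}$ with $c\ge0$ acts on the
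Laplace transform as
$\lim_n(1+c\,\partial_{\xi_u}\partial_{\zeta_v}/n)^n$, and hence preserves
${\mathcal P}$. Thus $\la e^{\xi\cdot\Phi+\zeta\cdot\bar\Phi}\ra_A$ belongs to
${\mathcal P}$.

By Hurwitz's theorem the function of $s$ in the statement has no zeros in
${\rm Re}\,s>0$. It is even and of order at most $4/3$, which gives the product
formula. Its coefficient of $s^{2k}$ is the left-hand side of (\ref{eq:gauss})
divided by $(k!)^2$, and is at most $(\sum_j\gamma_j)^k/k!$. This proves
(\ref{eq:gauss}).
\end{proof}

Finally let $A=0$, and multiply (\ref{eq:weight}) by
$\exp(w\sum_vh_v\phi_1(v))$ with $h_v\ge0$. We write $\int dv$ for $w\sum_v$
and $\la\cdot\,;\cdot\ra$ for the covariance, and put
\[
G(x,y):=\la\phi_2(x)\phi_2(y)\ra,\qquad M(x):=\la\phi_1(x)\ra .
\]
For $h=0$ let $u_4$ be the fourth cumulant of $\phi_1$, and let
\begin{align*}
T(x_1,\dots,x_4)&:=\int\prod_{i=1}^4G(x_i,v)\,dv,\\
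T'(x_1,\dots,x_4)&:=\sum\iint G(x_i,v)G(x_j,v)G(v,v')^2G(x_k,v')G(x_l,v')\,dv\,dv',
\end{align*}
where the sum is over the three pairings $\{i,j\},\{k,l\}$ of $\{1,2,3,4\}$.
The following inequalities are known; see the Appendix.

\begin{prop}\label{prop:RW}
\begin{enumerate}
\item\label{RW1} $M(x)$ and $\la\phi(x)\cdot\phi(y)\ra$ are nonnegative,
nondecreasing in $J$ and $h$, and nonincreasing in $a$.
\item\label{RW2} $G$ is nonnegative and nonincreasing in $h$. Moreover,
$M(x)=\int G(x,v)h_v\,dv$ and
\begin{align*}
\la\phi_1(x)\phi_1(y)\ra&\le G(x,y)+M(x)M(y),\\
\la\phi_1(x);\phi(u)\cdot\phi(v)\ra&\le G(x,u)M(v)+G(x,v)M(u).
\end{align*}
\item\label{RW3} If $h=0$, then $u_4\le0$,
$\ 0\le u_4+6\lambda T\le36\lambda^2T'$, and
\[
-4\lambda T(x,y,v,v)\le\tfrac12\la\phi_1(x)\phi_1(y);|\phi(v)|^2\ra-G(x,v)G(y,v)\le0 .
\]
\end{enumerate}
\end{prop}

\section{Lattice approximation and estimates of the vacuum}\label{sec:vacuum}

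Fix $\lambda>0$. For $N,L\in{\mathbb N}$ let $\varepsilon=2^{-N}$ and
$\Lambda=(\varepsilon\Z/L\Z)^2$, with
$\int_\Lambda dx=\varepsilon^2\sum_x$. The lattice gradient and Laplacian are
$\nabla$ and $\triangle$. Points of $\R\times\Lambda$ are written $z=(t,x)$.
Their dual variables are $k=(\omega,p)$, with
$p\in(2\pi\Z/L)^2\cap(-\pi/\varepsilon,\pi/\varepsilon]^2$, and
\[
\int dk:=\frac1{L^2}\sum_p\int\frac{d\omega}{2\pi},\qquad
\hat p^2:=\sum_{i=1}^2\frac4{\varepsilon^2}\sin^2\frac{\varepsilon p_i}2,\qquad
\hat k^2:=\omega^2+\hat p^2,
\]
with $\hat p\ge0$. In this section $c$ and $C$ are positive constants which
depend only on $\lambda$. Since $\hat p\ge2|p|/\pi$, we have, uniformly in $N$
and $L$,
\begin{equation}\label{eq:int}
\int(\hat k^2+b)^{-s}dk\le C_sb^{3/2-s},\qquad b\ge1,\ s>3/2 .
\end{equation}
Let $D_b$ be the function with Fourier transform $(\hat k^2+b)^{-1}$. The
renormalization constants are the usual ones:
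\[
C_1:=D_1(0),\qquad C_2:=\int D_1(z)^3dz,\qquad a:=r-4\lambda C_1+8\lambda^2C_2 .
\]
On $L^2((\R^2)^\Lambda)$ let
$\pi_j(x)=-i\varepsilon^{-2}\partial/\partial\phi_j(x)$ and
\begin{align*}
H_r&:=\int_\Lambda\Big(\frac12|\pi|^2+\frac12|\nabla\phi|^2+\frac a2|\phi|^2
+\frac\lambda4|\phi|^4-rC_1\Big)dx,\\
Q&:=\int_\Lambda(\phi_1\pi_2-\phi_2\pi_1)\,dx,\qquad K:=H_r-\mu Q .
\end{align*}
Then $H_r=H_0+r{\mathcal N}$, where
${\mathcal N}:=\int_\Lambda(\frac12|\phi|^2-C_1)dx$. The operator $Q$ commutes
with $H_r$, and multiplication by $\Phi(x)$ raises it by one. Both $H_r$ and
$K$ are bounded below and have compact resolvent. The ground state $\Omega$ of
$H_r$ is simple and strictly positive, and we denote its energy by $E(r)$.

Let $\la\cdot\ra_\mu$ be the normalized trace over the ground states of $K$,
and let $\tilde K:=K-\inf{\rm spec}\,K$. We use the same symbol for the
functional on polynomials in commuting variables $\phi_j(t,x)$ given by
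\[
\Big\la\prod_{i=1}^n\phi_{j_i}(t_i,x_i)\Big\ra_\mu
:=\big\la\phi_{j_1}(x_1)e^{-(t_1-t_2)\tilde K}\phi_{j_2}(x_2)\cdots
e^{-(t_{n-1}-t_n)\tilde K}\phi_{j_n}(x_n)\big\ra_\mu
\]
for $t_1\ge\dots\ge t_n$. We write $\phi(f)=\int f\phi$, for $f$ on $\Lambda$
or on $\R\times\Lambda$.

The results of Section \ref{sec:ineq} apply to this functional. Indeed, take
$m_0>|\mu|$ and write $K$ as the sum of
$K_0=\frac12\int(|\pi|^2+m_0^2|\phi|^2)-\mu Q$ and a polynomial bounded below.
By Mehler's formula the kernel of $e^{-\delta K_0}$ is a constant times
\begin{equation}\label{eq:mehler}
\exp\Big(\frac{m_0}{2\sinh\delta m_0}\int_\Lambda\big[e^{\delta\mu}\Phi\bar\Phi'
+e^{-\delta\mu}\bar\Phi\Phi'-\cosh(\delta m_0)(|\Phi|^2+|\Phi'|^2)\big]dx\Big).
\end{equation}
So the Trotter approximation of ${\rm Tr}\,e^{-\beta K}$ has the form
(\ref{eq:weight}), with $w=\delta\varepsilon^2$, $A_e=\delta\mu$ on temporal
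edges and $A_e=0$ on spatial edges. Its correlation functions converge to those
above as $\delta\to0$ and then $\beta\to\infty$, with $N$ and $L$ fixed. For
$\mu=0$ the time integrals in Proposition \ref{prop:RW} converge as well,
because $H_r$ has a spectral gap.

For the rest of this section $\mu=0$. Let $G(z)=G(z,0)$ and
$\chi:=\int G(z)dz$. The same approximation transfers the Gaussian domination
and the infrared bound of \cite{FSS}:
\begin{equation}\label{eq:IR}
\la e^{\int g\cdot\phi}\ra_0\le\exp\Big(\frac12\int\frac{|\hat g(k)|^2}{\hat k^2}dk\Big),
\qquad 0\le\hat G(k)\le\min\{\chi,\hat k^{-2}\}.
\end{equation}
Let $m=m(r)>0$ be the bottom of the support of the spectral measure of
$\phi_1(0)\Omega$ for $H_r-E(r)$. Then $0\le G(t,x)\le G(t,0)$, and
$e^{mt}G(t,0)$ decreases to a positive limit as $t\to\infty$.

We begin with large $r$, where we adapt the method of \cite{BFSo2}.

\begin{prop}\label{prop:weak}
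There is $r_0=r_0(\lambda)\ge4$ such that for $r\ge r_0$ and all $N,L$ there is
$b\ge1$ with
\[
|b-r|+|\chi^{-1}-r|+|G(0)-C_1|\le C\sqrt r,\qquad
\|G-D_b\|_\infty+\|G\|_2^2\le\frac C{\sqrt r},\qquad m^2\ge\frac r2 .
\]
\end{prop}

\begin{proof}
We first assume that $\chi\le\chi_0$, with $\chi_0\le1/2$ a small constant.
By rotation invariance
$\la|\phi(z)|^2\phi_1(z)\phi_1(0)\ra_0=4G(0)G(z)+\frac43u_4(z,z,z,0)$. Hence
the equation of motion and Proposition \ref{prop:RW}\ref{RW3} give
\begin{equation}\label{eq:SD}
(-\partial_t^2-\triangle+a+4\lambda G(0))G-8\lambda^2G^3*G+R=\delta_0,
\qquad0\le R\le C\,\psi*G,
\end{equation}
where $\psi:=G\cdot(G^2*G^2)$. Define
\[
b:=r+4\lambda(G(0)-C_1)-8\lambda^2\Big(\int G^3-C_2\Big),\qquad
\Sigma(k):=4\lambda^2\int G^3|1-e^{ik\cdot z}|^2dz .
\]
Then (\ref{eq:SD}) reads $(\hat k^2+\Sigma+b)\hat G=1-\hat R$.

By (\ref{eq:int}), (\ref{eq:IR}) and the Hausdorff--Young inequality,
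\begin{equation}\label{eq:Lq}
\|G\|_q\le C_q\,\chi^{3/(2q)-1/2},\qquad2\le q<3 .
\end{equation}
Young's inequality gives $\|\psi\|_1\le\|G\|_{5/2}^5\le C\chi^{1/2}$. Setting
$k=0$ we obtain $0\le\chi^{-1}-b\le C\chi^{1/2}$. We fix $\chi_0$ so that this
implies $b\ge(2\chi)^{-1}\ge1$.

Let $\hat\Gamma:=(\hat k^2+\Sigma+b)^{-1}$. With $b'=b+8\lambda^2\int G^3$ we
have $\Gamma=\sum_{n\ge0}(8\lambda^2D_{b'}*G^3)^{*n}*D_{b'}\ge0$. Therefore
$0\le G=\Gamma-\Gamma*R\le\Gamma$. The function
$n(k):=(\hat k^2+\Sigma(k))^{1/2}$ is even and subadditive, so
\[
|\hat\Gamma(k)-\hat\Gamma(k-q)|\le n(q)\big(\hat\Gamma(k)^{1/2}\hat\Gamma(k-q)
+\hat\Gamma(k)\hat\Gamma(k-q)^{1/2}\big).
\]
Taking the $L^{4/3}$-norm in $k$ we get
$\|(1-e^{iq\cdot z})\Gamma\|_4\le2n(q)\|\hat\Gamma\|_2^{3/2}\le Cn(q)b^{-3/8}$.
By H\"older's inequality and (\ref{eq:Lq}),
\[
\Sigma(q)\le C\|(1-e^{iq\cdot z})\Gamma\|_4^{1/2}\|G\|_{20/7}^{5/2}
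\le C\Big(\frac{\hat q^2+\Sigma(q)}b\Big)^{1/4}.
\]
Since $b\ge1$, it follows that
\begin{equation}\label{eq:Sigma}
\Sigma(q)\le C(1+\hat q^2/b)^{1/4}.
\end{equation}
Consequently
\[
\|G-D_b\|_\infty\le\int\frac{\Sigma(k)\,dk}{(\hat k^2+b)^2}
+C\|\Gamma\|_2\|\psi\|_1\|G\|_2\le Cb^{-1/2}.
\]
By (\ref{eq:int}), $\|D_b-D_1\|_\infty\le C\sqrt b$. Hence
$\|G-D_1\|_\infty\le C\sqrt b$. As $\|G\|_2$ and $\|D_1\|_2$ are bounded, also
$|\int G^3-C_2|\le C\sqrt b$. Thus $|b-r|\le C\sqrt b$.

Next we estimate $m$. Multiply (\ref{eq:SD}) by $e^{\sigma t}$ with
$0<\sigma<m$ and integrate. Since $R\ge0$,
\[
\Big(b-\sigma^2-8\lambda^2\int G^3(\cosh\sigma t-1)dz\Big)\int Ge^{\sigma t}dz\le1 .
\]
The last integral diverges as $\sigma\uparrow m$, so
$b\le m^2+8\lambda^2\int G^3(\cosh mt-1)dz$. Suppose that $m^2\le b$. On
$|t|\le1/m$ we have $\cosh mt-1\le2(1-\cos mt)$, and this region contributes at
most $2\Sigma(m,0)\le C$ by (\ref{eq:Sigma}). On $|t|\ge1/m$ we have
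\[
e^{m|t|}G(t,x)\le e\,G(1/m,0)\le e\,G(b^{-1/2},0)
\le e\,D_b(b^{-1/2},0)+Cb^{-1/2}\le C\sqrt b ,
\]
and this region contributes at most $C\sqrt b\,\|G\|_2^2\le C$. So in all cases
$m^2\ge b-C$.

Finally, for fixed $N$ and $L$ the function $\chi$ is continuous in $r$ and
tends to $0$ as $r\to\infty$. If $\chi=\chi_0$ at some $r$, then
$r\le b+C\sqrt b\le C$. Hence $\chi\le\chi_0$ for all $r$ above a constant
independent of $N$ and $L$, and the assertion follows.
\end{proof}

For $r\ge r_0$ and $\varepsilon\le r^{-1/2}$ choose
$\ell\in\varepsilon{\mathbb N}\cap[r^{-1/2},2r^{-1/2}]$, and let
$B=B(r)\subset\R\times\Lambda$ be a cube of side $\ell$. Testing with
$g=(1-{\rm dist}(\cdot,B)/\ell)_+$ gives
$D_b(1_B,1_B)\ge\ell^6/(g,(-\partial_t^2-\triangle+b)g)\ge c\ell^5$. Here and
below a kernel also denotes its bilinear form. After enlarging $r_0$,
Proposition \ref{prop:weak} therefore yields
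\begin{equation}\label{eq:cube}
G(1_B,1_B)\ge c\ell^5,\qquad\|G\|_2^2\le C\ell,\qquad\chi\le C\ell^2 .
\end{equation}

\begin{prop}\label{prop:charge}
For all $r$, $N$ and $L$ it holds that $H_r-E(r)\ge m(r)|Q|$.
\end{prop}

\begin{proof}
Let $k\ge1$, and let $F$ be a monomial with $k+j$ factors $\Phi(x)$ and $j$
factors $\bar\Phi(x)$. Put $X_t=\sum_x\Phi(t,x)$ and $s=e^{-mt}$, and apply
(\ref{eq:gauss}) to $X_0+sX_t$ and $s\bar X_0+\bar X_t$. The expectation of
their product is at most $4s\la|X_0|^2\ra_0$. Since all monomials have
nonnegative expectation,
\[
s^{2j}\big(F\Omega,e^{-t(H_r-E(r))}F\Omega\big)
\le(k+2j)!\,\big(4s\la|X_0|^2\ra_0\big)^{k+2j}.
\]
Letting $t\to\infty$, we see that the spectral measure of $F\Omega$ is
supported in $[km,\infty)$. These vectors are total in the eigenspace $Q=k$,
because $\Omega>0$ and $\Omega^2d\phi$ has exponential moments. Negative $k$
follow by the symmetry $\Phi\mapsto\bar\Phi$.
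\end{proof}

Now we treat arbitrary $r$. For $f\ge0$ on $\Lambda$ with $\int f=1$ let
$W_f:=\frac12\int_\Lambda|f*\phi|^2dx$. The perturbation $-W_f$ is
ferromagnetic.

\begin{prop}\label{prop:stab}
For every $r\in\R$ there are $h>0$ and $N_0$, depending only on $\lambda$ and
$r$, with the following property. For $N\ge N_0$, all $L$, all $f$ as above and
$\kappa\in[0,1]$, the ground state of $H_r-\kappa W_f$ satisfies
\begin{equation}\label{eq:stab}
\la|\phi(g)|^2\ra\le h^2\|g\|_1^2+\|g\|_2^2,\qquad g:\Lambda\to[0,\infty).
\end{equation}
Moreover,
\begin{equation}\label{eq:W}
W_f\le H_r-E(r)+\tfrac12L^2(h^2+\|f\|_2^2).
\end{equation}
\end{prop}

\begin{proof}
Let $r'\ge\max\{r,r_0\}$ be large and $h:=(r')^2$. Let $M(s,\kappa)$ be the
expectation of $\phi_1(x)$ in the ground state of
$H_s-\kappa W_f-h\int_\Lambda\phi_1$, and let $G_h$ be the two-point function
of $\phi_2$ in that state. By Proposition \ref{prop:RW}\ref{RW2},
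$M=h\int G_h$.

We first estimate $M(r',0)$. Let $G$, $\chi$ and $B$ refer to $r'$. By
Proposition \ref{prop:LY} and passage to the limit,
\[
\Psi(s):=\log\la e^{s\phi_1(1_B)}\ra_0=\gamma_0s^2+\sum_{j\ge1}\log(1+\gamma_js^2),
\qquad\gamma_j\ge0 .
\]
Put $\gamma:=(\sum_{j\ge1}\gamma_j^2)^{1/2}$. Then $-12\gamma^2$ is the fourth
cumulant of $\phi_1(1_B)$. By Proposition \ref{prop:RW}\ref{RW3}, the
inequalities of Young and H\"older, and (\ref{eq:cube}),
\[
12\gamma^2\ge(6\lambda-108\lambda^2\|G\|_2^2)\|G*1_B\|_4^4
\ge c\,\ell^{-9}G(1_B,1_B)^4\ge c\ell^{11}.
\]
In particular $s_*:=\gamma^{-1/2}\le h$ for large $r'$. In the field $s_*1_B$
the second moment of $\phi_2(1_B)$ equals $\Psi'(s_*)/s_*$, again by
Proposition \ref{prop:RW}\ref{RW2}. By monotonicity in the field and
$\gamma_js_*^2\le1$,
\[
G(1_B,1_B)-G_h(1_B,1_B)\ge\Psi''(0)-\frac{\Psi'(s_*)}{s_*}
=\sum_{j\ge1}\frac{2\gamma_j^2s_*^2}{1+\gamma_js_*^2}\ge\gamma .
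\]
Since $G-G_h\ge0$, the left-hand side is at most $\ell^3(\chi-\int G_h)$. Hence
$\chi-\int G_h\ge c\ell^{5/2}$, and
\[
\frac h{M(r',0)}\ge\frac1\chi+\frac{c\ell^{5/2}}{\chi^2}
\ge r'-C\sqrt{r'}+c(r')^{3/4}.
\]

By the last inequality in Proposition \ref{prop:RW}\ref{RW2}, both
$-\partial_sM$ and $\partial_\kappa M$ are at most $M\int G_h=M^2/h$.
Therefore
\[
\frac h{M(r,\kappa)}\ge\frac h{M(r',0)}-(r'-r)-1
\ge r-1-C\sqrt{r'}+c(r')^{3/4}\ge1,
\]
if $r'$ is chosen large enough in terms of $\lambda$ and $r$. Thus $M\le h$ and
$\int G_h\le1$ at $(r,\kappa)$.

In this state the spectral measure $\sigma$ of $\phi_2(g)$ satisfies
$\int y\,\sigma(dy)=\frac12\|g\|_2^2$ by the canonical commutation relations,
and $\int2y^{-1}\sigma(dy)\le\|g\|_2^2\int G_h$. By the Cauchy--Schwarz
inequality its total mass $\la\phi_2(g)^2\ra$ is at most $\frac12\|g\|_2^2$. So
Proposition \ref{prop:RW}\ref{RW2} gives (\ref{eq:stab}) in the field $h$, and
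Proposition \ref{prop:RW}\ref{RW1} allows us to remove the field.

The derivative in $\kappa$ of the ground state energy is $-\la W_f\ra$, which
is at least $-\frac12L^2(h^2+\|f\|_2^2)$. Integrating over $\kappa\in[0,1]$ we
obtain (\ref{eq:W}).
\end{proof}

Let $\phi_\Lambda:=L^{-2}\int_\Lambda\phi\,dx$, and define
\[
\om_{N,L}(r):=\la|\phi_\Lambda|^2\ra_0,\qquad
\om(r):=\liminf_{N,L\to\infty}\om_{N,L}(r),\qquad e(r):=G(0)-C_1 .
\]
These functions are nonincreasing, and $E'(r)=L^2e(r)$. The vacuum has
long-range order when $\om(r)>0$. By (\ref{eq:stab}),
$\om_{N,L}(r)\le h^2+1$ for $N\ge N_0$. We have
\begin{equation}\label{eq:massless}
\frac1{L^2}\sum_{p\ne0}\frac1{2\hat p}\le C_1+C,
\end{equation}
because $\hat p^{-1}-(\hat p^2+1)^{-1/2}\le\min\{\hat p^{-1},\hat p^{-3}\}$.
Hence (\ref{eq:IR}) and Proposition \ref{prop:weak} give
\begin{equation}\label{eq:e}
-C\max\{r,r_0\}^{1/2}\le e(r)\le\tfrac12\om_{N,L}(r)+C .
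\end{equation}

\begin{prop}\label{prop:order}
$\om(r)/\sqrt{|r|}\to\infty$ as $r\to-\infty$. In particular,
$r_c:=\sup\{r;\ \om(r)>0\}>-\infty$.
\end{prop}

\begin{proof}
Fix $\delta\in(0,1)$, let $r'$ be large and let $B=B(r')$. Let $G_s$ be the
two-point function with mass parameter $r'-s1_B$, and let $P$ be multiplication
by $1_B$. Let $y(s)$ be the operator norm of $PG_sP$. By (\ref{eq:cube}),
$y(0)\ge c\ell^2$. Let $u\ge0$ be a normalized eigenfunction of $PG_0P$ with
eigenvalue $y(0)$.

By Proposition \ref{prop:RW}, $0\le\partial_sG_s\le G_sPG_s$ as kernels. Hence
$y(s)\le y(0)/(1-sy(0))$ for $s\le s_1:=(1-\delta)/y(0)$, and Gronwall's
inequality gives $\|PG_s(z,\cdot)\|_2\le\delta^{-1}\|PG_0(z,\cdot)\|_2$. Thus
\[
\|G_su\|_\infty^2\le C\delta^{-2}\ell,\qquad
\int_B\int G_s(z,z')^2dz'dz\le C\delta^{-2}\ell^4 .
\]
The lower bound in Proposition \ref{prop:RW}\ref{RW3} now shows that
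$\zeta(s):=G_s(u,u)$ satisfies
\[
\zeta'(s)\ge\|PG_su\|_2^2-C\delta^{-4}\ell^5\ge\zeta(s)^2-C\delta^{-4}\ell^5 .
\]
Since $\zeta\ge\zeta(0)=y(0)\ge c\ell^2$, for $r'$ large in terms of $\delta$
we have $\zeta'\ge(1-\delta)\zeta^2$. Therefore
$\zeta(s_1)\ge y(0)/(2\delta)$.

We have $s_1\le C'r'$ with $C'$ depending only on $\lambda$. So by monotonicity
the two-point function at $r=-C'r'$ satisfies $G(u,u)\ge c\ell^2/\delta$. On the
other hand, $|\hat u|^2\le\ell^3$ and $\|u\|_2=1$. Separating the regions
$p=0$, $0<\hat p\le1/\ell$ and $\hat p>1/\ell$, we get from (\ref{eq:IR})
\[
G(u,u)\le\tfrac12\ell^3\om_{N,L}(r)+C\ell^2 .
\]
Hence $\om_{N,L}(r)\ge(c/\delta-C)/\ell$ for large $N$. As $\delta$ is
arbitrary, the assertion follows.
\end{proof}

\section{Construction of the ground states and the condensate}\label{sec:main}

In this section $r,\mu\in\R$ are arbitrary. We denote by $C_r$ and $C_{r,\mu}$
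constants which depend on $\lambda$ and on the indicated parameters. All
estimates hold for every $L$ and for $N$ larger than a number depending only on
$\lambda$, $r$ and $\mu$. The pressure is
\[
p_{N,L}(\mu):=L^{-2}\big(E(r)-\inf{\rm spec}\,K\big).
\]
It is an even convex function of $\mu$, and it is nonnegative because
$Q\Omega=0$.

\begin{lem}\label{lem:energy}
It holds that
\begin{equation}\label{eq:QH}
(4|\mu|+1)|Q|\le2(H_r-E(r))+C_{r,\mu}L^2 .
\end{equation}
Moreover, $p_{N,L}(\mu)$, $L^{-2}\la H_r-E(r)\ra_\mu$ and $L^{-2}\la|Q|\ra_\mu$
are at most $C_{r,\mu}$, and
\begin{equation}\label{eq:two}
\la|\phi(f)|^2\ra_\mu\le C_{r,\mu}\|f\|_1^2+\|f\|_2^2,\qquad f:\Lambda\to[0,\infty).
\end{equation}
\end{lem}

\begin{proof}
Let $r':=\max\{r,r_0,2(4|\mu|+1)^2\}$ and $r'':=2r-r'$. Then
$H_{r'}=2H_r-H_{r''}\le2H_r-E(r'')$. By Propositions \ref{prop:weak} and
\ref{prop:charge},
\[
(4|\mu|+1)|Q|\le H_{r'}-E(r')\le2(H_r-E(r))+2E(r)-E(r')-E(r'').
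\]
Since $E$ is concave,
$2E(r)-E(r')-E(r'')\le(r'-r)L^2(e(r'')-e(r'))$. This is at most $C_{r,\mu}L^2$
by (\ref{eq:e}) and Proposition \ref{prop:stab}, and so (\ref{eq:QH}) holds.

It follows that $K-E(r)\ge\frac12(H_r-E(r))-C_{r,\mu}L^2$. As
$\la K-E(r)\ra_\mu=-L^2p_{N,L}(\mu)\le0$, we obtain the bounds on the pressure,
the energy and the charge. For $\int f=1$, (\ref{eq:two}) follows from
(\ref{eq:W}) and the translation invariance of $\la\cdot\ra_\mu$. The general
case follows by homogeneity.
\end{proof}

The next lemma shows that the chemical potential does produce matter.

\begin{lem}\label{lem:pressure}
Let $\underline p(\mu):=\liminf_{N,L\to\infty}p_{N,L}(\mu)$. Then
$\underline p(\mu)\ge\om(r)\mu^2/12$, and $\underline p(\mu)/|\mu|^3\to\infty$
as $|\mu|\to\infty$.
\end{lem}

\begin{proof}
Let $s\le r$, let $\Omega_s$ be the ground state of $H_s$, and let $X$ be the
first component of $\phi_\Lambda$. Define
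$\vartheta(y)=\sin(\frac\pi4(1+Ly))$ for $|y|\le1/L$, and extend $\vartheta$ by
constants. Then $\vartheta(y)^2+\vartheta(-y)^2=1$. Put
\[
v:=(\Omega_s,2\vartheta(X)^2X\,\Omega_s),\qquad
\varphi:=\sqrt2\,\vartheta(X)\exp\Big(i\mu v\int_\Lambda\phi_2\,dx\Big)\Omega_s .
\]
By the symmetry $\phi_1\mapsto-\phi_1$ we have $\|\varphi\|=1$ and
$(\varphi,{\mathcal N}\varphi)=L^2e(s)$. Also $(\varphi,Q\varphi)=\mu v^2L^2$.
The identity
$(F\Omega_s,(H_s-E(s))F\Omega_s)=\frac12\int_\Lambda\|(\pi(x)F)\Omega_s\|^2dx$
gives
\[
(\varphi,(H_s-E(s))\varphi)\le\tfrac12\mu^2v^2L^2+1 .
\]
Since $H_r=H_s+(r-s){\mathcal N}$ and $E(r)\ge E(s)+(r-s)L^2e(r)$, the
variational principle yields
\[
p_{N,L}(\mu)\ge\tfrac12\mu^2v^2-L^{-2}-(r-s)(e(s)-e(r)).
\]

In the state $\Omega_s$ we have $v\ge(\la|X|\ra-1/L)_+$. By H\"older's
inequality and $u_4\le0$,
$\la|X|\ra^2\ge\la X^2\ra^3/\la X^4\ra\ge\om_{N,L}(s)/6$. The choice $s=r$ gives
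the first assertion. The choice $s=r-\mu^2/12$, together with (\ref{eq:e}),
gives
\[
\underline p(\mu)\ge\frac{\mu^2}{24}\,\om\Big(r-\frac{\mu^2}{12}\Big)-C_r\mu^2 .
\]
So the second assertion follows from Proposition \ref{prop:order}.
\end{proof}

We also check that the effect of $\mu$ on the field does not escape to infinite
momenta as $N\to\infty$.

\begin{lem}\label{lem:visible}
There is $\mu_0=\mu_0(\lambda,r)$ with the following property. For
$|\mu|\ge\mu_0$ there is a dyadic number $\eta>0$ such that the normalized
indicator function $f$ of a square of side $\eta$ satisfies
\[
\liminf_{N,L\to\infty}\big(\la|\phi(f)|^2\ra_\mu-\la|\phi(f)|^2\ra_0\big)\ge1 .
\]
\end{lem}

\begin{proof}
Let $\mu$ be so large that $r':=2\mu^2>\max\{r,r_0\}$. By Propositions
\ref{prop:weak} and \ref{prop:charge}, $\mu Q\le H_{r'}-E(r')$, that is,
$K\ge E(r')-(r'-r){\mathcal N}$. Take the expectation, and use
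$E(r')-E(r)\ge(r'-r)L^2e(r')$ and (\ref{eq:e}). This gives
\begin{equation}\label{eq:emu}
e_\mu:=L^{-2}\la{\mathcal N}\ra_\mu\ge\frac{p_{N,L}(\mu)}{2\mu^2-r}-C|\mu| .
\end{equation}

Let $U:=\frac12\int_\Lambda|\phi|^2dx-W_f$. This quadratic form has the Fourier
multiplier $j(p):=1-|\hat f(p)|^2$, and
$0\le j(p)\le\min\{1,C\eta^2\hat p^2\}$. Put $\kappa=\eta^{-1/2}$, so that
$\kappa j(p)\le\hat p^2/2$ for small $\eta$. The function
$\exp(\kappa\int_0^\tau U\,dt)$ is a Gaussian average of exponentials of linear
forms. By (\ref{eq:IR}) its vacuum expectation is therefore at most its
expectation for the massless free field. Letting $\tau\to\infty$ we obtain
\[
\kappa U-(H_r-E(r))\le\sum_{p\ne0}\big(\hat p-\sqrt{\hat p^2-\kappa j(p)}\big)
\le\sum_{p\ne0}\Big(\frac{\kappa j(p)}{2\hat p}+\frac{\kappa^2j(p)^2}{\hat p^3}\Big).
\]
Since $L^{-2}\sum_{p\ne0}j(p)^2\hat p^{-3}\le C\eta$, Lemma \ref{lem:energy}
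gives
$L^{-2}\la U\ra_\mu\le L^{-2}\sum_{p\ne0}j(p)/(2\hat p)+C_{r,\mu}\sqrt\eta$.
Hence, by (\ref{eq:massless}) and then (\ref{eq:IR}),
\begin{align*}
\tfrac12\la|\phi(f)|^2\ra_\mu=C_1+e_\mu-L^{-2}\la U\ra_\mu
&\ge e_\mu-C-C_{r,\mu}\sqrt\eta+\frac1{L^2}\sum_{p\ne0}\frac{|\hat f(p)|^2}{2\hat p}\\
&\ge e_\mu-C_r-C_{r,\mu}\sqrt\eta+\tfrac12\la|\phi(f)|^2\ra_0 .
\end{align*}
By (\ref{eq:emu}) and Lemma \ref{lem:pressure},
$\liminf_{N,L}e_\mu\to\infty$ as $|\mu|\to\infty$. So it suffices to choose
first $\mu_0$ and then $\eta$.
\end{proof}

We can now remove the cut-offs. Let ${\mathcal T}$ be the separable Banach space
of functions on $\R^3$ with finite norm
\[
\|F\|_{\mathcal T}:=\int_\R\sum_{n\in\Z^2}\|F(t,\cdot)\|_{L^2(n+[0,1)^2)}\,dt .
\]
It contains ${\mathcal S}(\R^3)$. For $F\in{\mathcal T}$ let $F^{N,L}$ be
obtained by periodizing $F$ in space and averaging over the lattice cells. We
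write $\Phi(F)$, $\bar\Phi(F)$ and $\phi(F)$ for the lattice fields smeared with
$F^{N,L}$; they are linear in $F$. Let $\tau_z$ be the translation by
$z\in\R^3$. Let $\Theta$ be the antilinear automorphism which maps
$\phi_j(t,x)$ to $\phi_j(-t,x)$.

\begin{thm}\label{thm:main}
Let $\lambda>0$ and $r,\mu\in\R$. Every sequence with $N\to\infty$ and
$L\to\infty$ has a subsequence along which the limits
\[
S_\mu(P):=\lim\la P\ra_\mu,\qquad S_0(P):=\lim\la P\ra_0,\qquad
\varrho:=\lim L^{-2}\la Q\ra_\mu
\]
exist and are finite, for all polynomials $P$ in $\Phi(F)$ and $\bar\Phi(F)$,
$F\in{\mathcal T}$. Any such limits have the following properties.
\begin{enumerate}
\item\label{main1} $S_\mu$ is invariant under the translations of $\R^3$ and
under $\Phi\mapsto e^{i\alpha}\Phi$. It satisfies $S_\mu(\Theta P\cdot P)\ge0$
if the test functions in $P$ are supported in $\{t\ge0\}$, and
\[
\Big|S_\mu\Big(\prod_{i=1}^k\Phi(F_i)\bar\Phi(F_i')\Big)\Big|
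\le C_{r,\mu}^k\,k!\prod_{i=1}^k\|F_i\|_{\mathcal T}\|F_i'\|_{\mathcal T}.
\]
\item\label{main2} For nonnegative $F,F'\in{\mathcal S}(\R^3)$ with integral one,
\[
S_\mu(\phi(F)\cdot\phi(F'))\ge S_0(\phi(F)\cdot\phi(F')),\qquad
\liminf_{|z|\to\infty}S_\mu(\phi(F)\cdot\phi(\tau_zF'))\ge\om(r).
\]
In particular, if $r<r_c$, then $S_\mu$ has off-diagonal long-range order for
every $\mu$.
\item\label{main3} $\mu\varrho\ge\underline p(\mu)$. Thus, if $r<r_c$, then
$|\varrho|\ge\om(r)|\mu|/12>0$ for every $\mu\ne0$. For every $r$, the density
$|\varrho|$ grows faster than $\mu^2$ as $|\mu|\to\infty$.
\item\label{main4} If $r\ge r_0$ and $\mu^2<r/2$, then $\varrho=0$. If $r$ is
arbitrary and $|\mu|\ge\mu_0(\lambda,r)$, then the first inequality in
\ref{main2} is strict for some $F=F'$.
\end{enumerate}
\end{thm}

\begin{proof}
The time integrals of $\|F^{N,L}(t,\cdot)\|_1$ and $\|F^{N,L}(t,\cdot)\|_2$ are
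at most $\|F\|_{\mathcal T}$. Since $e^{-t\tilde K}$ is a contraction,
(\ref{eq:two}) implies
$\la\Phi(F)\bar\Phi(F')\ra_\mu\le C_{r,\mu}\|F\|_{\mathcal T}\|F'\|_{\mathcal T}$
for $F,F'\ge0$. For the moment bound we may assume that the $F_i$ and $F_i'$ are
nonnegative and have norm one, because all monomials have nonnegative
expectation. Applying (\ref{eq:gauss}) to $\sum_iF_i$ and $\sum_iF_i'$, we get
\[
(k!)^2\Big\la\prod_{i=1}^k\Phi(F_i)\bar\Phi(F'_i)\Big\ra_\mu\le k!\,(C_{r,\mu}k^2)^k .
\]
As $k^k\le e^kk!$, this is the bound in \ref{main1}, uniformly in $N$ and $L$.
Monomials with unequal numbers of $\Phi$ and $\bar\Phi$ have expectation zero.
Hence a diagonal argument and Lemma \ref{lem:energy} give the subsequence.

Reflection positivity holds on the lattice because $K$ is self-adjoint. So do
$U(1)$-invariance and the invariance under time translations. Invariance under
a given dyadic space translation holds for large $N$. These properties pass to
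the limit, and translations act continuously on ${\mathcal T}$. This proves
\ref{main1}.

The first inequality in \ref{main2} follows from Theorem \ref{thm:para} and
(\ref{eq:mehler}). For the second, regard $2\hat G(k)dk$ as a measure on $\R^3$.
Its mass on the line $p=0$ is $\om_{N,L}(r)$, which is bounded. By
(\ref{eq:IR}), the part of this mass outside any neighborhood of the origin is
$O(L^{-2})$, and the measures are locally uniformly bounded. So along a further
subsequence they converge vaguely to $\om_*\delta_0+g(k)d^3k$, where
$\om_*\ge\om(r)$ and $0\le g(k)\le C|k|^{-2}$. By (\ref{eq:IR}) and Parseval's
identity, large $k$ contribute uniformly little to the two-point function. Hence
the Riemann--Lebesgue lemma gives
$S_0(\phi(F)\cdot\phi(\tau_zF'))\to\om_*$ as $|z|\to\infty$. Together with the
first inequality this proves \ref{main2}.

We have $\mu\la Q\ra_\mu=\la H_r-E(r)\ra_\mu+L^2p_{N,L}(\mu)\ge L^2p_{N,L}(\mu)$.
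So \ref{main3} follows from Lemma \ref{lem:pressure}.

If $r\ge r_0$ and $\mu^2<r/2$, then $|\mu|<m(r)$. By Proposition
\ref{prop:charge} the only ground state of $K$ is then $\Omega$, and
$\varrho=0$. Finally let $|\mu|\ge\mu_0$, take $f$ from Lemma
\ref{lem:visible}, and let $F(t,x)=\tau^{-1}1_{[0,\tau]}(t)f(x)$. Since
$[\phi_j(f),[K,\phi_j(f)]]=\|f\|_2^2$, we have
\[
\la|\phi(f)|^2\ra_\mu-\tau\|f\|_2^2\le\la\phi(F)\cdot\phi(F)\ra_\mu
\le\la|\phi(f)|^2\ra_\mu ,
\]
and likewise for $\mu=0$. For small $\tau$ this gives
$S_\mu(\phi(F)\cdot\phi(F))>S_0(\phi(F)\cdot\phi(F))$. By continuity on
${\mathcal T}$ we may replace $F$ by a smooth function.
\end{proof}

\begin{rem}
Theorem \ref{thm:para} also gives the usual finite-volume form of condensation,
namely $\la|\phi_\Lambda|^2\ra_\mu\ge\om_{N,L}(r)$ for all $N$, $L$ and $\mu$.
The vanishing of the density for $|\mu|$ below the mass gap, as in \ref{main4},
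is known in physics as the Silver Blaze property (see \cite{Co}).
\end{rem}

\begin{rem}
In Theorem \ref{thm:para} the vector $A$ is arbitrary. Hence the inequality of
the preceding remark remains true for a chemical potential $\mu(x)$ which
depends on the site in any way. Thus no static electric potential, random or
not, can destroy the long-range order of the lattice vacuum.
\end{rem}

\begin{rem}
We have not proved that the limits are independent of the subsequence, or that
they are invariant under spatial rotations. For $r>r_c$ our inequality compares
$S_\mu$ with a vacuum which has no long-range order, and condensation at large
$\mu$ remains open.
\end{rem}

\begin{cor}
Let ${\mathcal H}$ and $K_\infty\ge0$ be the Hilbert space and the generator of
time translations obtained from $S_\mu$ by the Osterwalder--Schrader
construction. If $r<r_c$, then for every $\mu$ the kernel of $K_\infty$ contains
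a vector which is not $U(1)$-invariant.
\end{cor}

\begin{proof}
The construction applies by Theorem \ref{thm:main}\ref{main1}. Let $F\ge0$ be
smooth, with compact support in $\{t>0\}$ and integral one, and let
$\varphi\in{\mathcal H}$ be the class of $\phi_1(F)$. By $U(1)$-invariance and
Theorem \ref{thm:main}\ref{main2},
$\lim_{t\to\infty}(\varphi,e^{-tK_\infty}\varphi)\ge\om(r)/2>0$. So the
projection of $\varphi$ on the kernel is nonzero. It changes sign under
$\Phi\mapsto-\Phi$.
\end{proof}

\appendix
\section{Appendix}

\subsection{The random walk representation}

We use the setting of Proposition \ref{prop:RW}. Part \ref{RW1} is Ginibre's
inequality for two-component fields (see \cite{Gi} and \cite{Du}). The other
parts are consequences of the representation of Brydges, Fr\"ohlich and Spencer
\cite{BFSp}, as in \cite{BFSo1}. We include the derivation to fix the constants
for two components.

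A walk $\gamma$ from $x$ to $y$ consists of sites $x=x_0,\dots,x_n=y$ and holding
times $s_0,\dots,s_n>0$. Let $t_v$ be its total time at $v$. Let $Z_\gamma$ be the
partition function with $|\Phi_v|^2$ replaced by $|\Phi_v|^2+2t_v$ in the
single-spin terms of (\ref{eq:weight}). The corresponding state
$\la\cdot\ra_\gamma$ has $a_v+2\lambda t_v$ in place of $a_v$. Define the positive
measure $\nu(d\gamma):=(Z_\gamma/Z)\prod_iJ_{x_{i-1}x_i}\prod_ids_i$, where $Z$ is
the original partition function. The representation states that for polynomials
$F$
\begin{equation}\label{eq:BFS}
\la\phi_j(x)F\ra=\sum_y\int_{x\to y}\nu(d\gamma)
\Big\la\frac{\partial F}{\partial\phi_j(y)}+\delta_{j1}wh_yF\Big\ra_\gamma .
\end{equation}
In particular the walks from $x$ to $y$ have total mass $G(x,y)$.

Take $j=1$ and $F=1$, $\phi_1(y)$ and $\phi(u)\cdot\phi(v)$ in turn, and use
\ref{RW1} to bound $\la\cdot\ra_\gamma$ by $\la\cdot\ra$. This gives the three
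formulas in \ref{RW2}. The choice $j=2$, $F=\phi_2(y)\phi_1(v)$ gives
$\la\phi_2(x)\phi_2(y);\phi_1(v)\ra\le0$, which is the monotonicity in $h$.

\subsection{The skeleton inequalities}

Let $h=0$, and abbreviate $x_i$ by $i$. By (\ref{eq:BFS}) and \ref{RW1},
\[
U(12|34):=\la\phi_1(1)\phi_1(2);\phi_2(3)\phi_2(4)\ra
=\int_{1\to2}\nu(d\gamma)\,(G_\gamma-G)(3,4)\le0,
\]
and $u_4$ is the sum of $U$ over the three pairings. Hence $u_4\le0$, and
\begin{equation}\label{eq:I}
I(x,y;v):=\tfrac12\la\phi_1(x)\phi_1(y);|\phi(v)|^2\ra
=G(x,v)G(y,v)+U(xy|vv)+U(xv|yv).
\end{equation}
Let $I_{s\gamma}$ be this quantity with $a_v+2\lambda st_v$ in place of $a_v$. Then
\begin{equation}\label{eq:interp}
(G-G_\gamma)(x,y)=2\lambda\int_0^1ds\int t_v\,I_{s\gamma}(x,y;v)\,dv
\le2\lambda\int t_v\,G(x,v)G(y,v)\,dv .
\end{equation}
Cutting a walk at one or two marked times gives
\begin{align*}
\int_{1\to2}t_v\,\nu(d\gamma)&=\int_{1\to v}G_\gamma(v,2)\,\nu(d\gamma)
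=G(1,v)G(v,2)+U(1v|v2),\\
\int_{1\to2}t_vt_{v'}\,\nu(d\gamma)&\le G(v,v')\big[G(1,v)G(v',2)+G(1,v')G(v,2)\big].
\end{align*}
The first formula and (\ref{eq:interp}) show that $-U\le2\lambda T$. This gives
$u_4+6\lambda T\ge0$ and, by (\ref{eq:I}), the last assertion of \ref{RW3}.

Apply that assertion to $I_{s\gamma}$. Since $G_\gamma\le G_{s\gamma}\le G$,
\begin{align*}
I_{s\gamma}(3,4;v)\ge{}&G(3,v)G(4,v)-4\lambda T(3,4,v,v)\\
&-(G-G_\gamma)(3,v)\,G(4,v)-G(3,v)\,(G-G_\gamma)(4,v).
\end{align*}
Insert this into the equality in (\ref{eq:interp}), bound $G-G_\gamma$ by the
inequality in (\ref{eq:interp}), and integrate over walks from $1$ to $2$. Use the
two cutting formulas and $U(1v|v2)\ge-2\lambda T(1,2,v,v)$. The main term is
$2\lambda T$. The error is the term of $T'$ with the pairing $\{1,2\},\{3,4\}$,
with coefficient $12\lambda^2$, plus the other two terms, with coefficient
$8\lambda^2$. Hence $-U\ge2\lambda T-12\lambda^2T'$. Summing over the pairings we
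obtain $u_4+6\lambda T\le36\lambda^2T'$.

\end{document}
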